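\documentclass[a4paper,10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newenvironment{claimproof}{\par\noindent\textit{Proof of the claim:}\ }{\hfill$\blacksquare$\par\medskip}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\ST}{\mathcal{S}_T}

\begin{document}
\title{Boundary-$2$-transitive groups acting on trees\\ \large Residue characteristic or independence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $T$ be a thick locally finite tree, and let $G\leq\Aut(T)$ be closed and $2$-transitive on the set of ends. We prove a dichotomy. If no non-trivial element of $G$ fixes a half-tree, then $G$ has a residue characteristic, as an algebraic group does: it is locally pro-$p$, and all vertex degrees are of the form $p^a+1$. Otherwise, if $G$ is topologically simple, it satisfies Tits' independence property up to a virtually nilpotent quotient. No assumption is made on the local action, and the classification of finite simple groups is not used. This answers a question of Reid. We deduce that an accumulation point in the Chabauty space of such simple groups is either of the first kind, or has a compact open subgroup with infinite abelianisation.
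\end{abstract}

\tableofcontents

\section{Introduction}
\begin{flushright}
\begin{minipage}[t]{0.5\linewidth}\itshape\small
Je plie, et ne romps pas.\\
\upshape (La Fontaine, \emph{Le Ch\^ene et le Roseau}, 1668)
\end{minipage}
\end{flushright}

A simple algebraic group of relative rank $1$ over a non-archimedean local field acts $2$-transitively on the ends of its Bruhat--Tits tree. The group is locally pro-$p$, where $p$ is the residue characteristic, and each of its elements is determined by its action on any half-tree. The universal groups of M.~Burger and S.~Mozes \cite{BM} with $2$-transitive local action are also $2$-transitive on the ends, but they behave in the opposite way. They have the independence property of J.~Tits \cite{Tits}: the two sides of an edge can be moved independently.

P.-E.~Caprace and N.~Radu \cite{CR} placed both families in one space. Let $T$ be a locally finite tree that is \emph{thick}, meaning that all degrees are at least $3$. Let $\ST$ be the set of isomorphism classes of topologically simple closed subgroups of $\Aut(T)$ that are $2$-transitive on the set of ends $\partial T$. They showed that the Chabauty topology makes $\ST$ compact Hausdorff, and proposed to look for new simple groups among its accumulation points. T.~Stulemeijer \cite{Stu} proved that the quasi-split algebraic groups form a closed subset, whose accumulation points are the groups of positive characteristic. This leaves two general questions: \textit{how much of the contrast between the two families survives for an arbitrary point of $\ST$, and which points can be limits?}

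Deleting an edge of $T$ leaves two \emph{half-trees} $D$ and $\overline D$. For $G\leq\Aut(T)$, let $R(D)$ be the \emph{rigid stabiliser} of $D$, that is, the group of elements of $G$ fixing $\overline D$ pointwise. If the edge is $e$ and $G$ has no inversions, then $R(D)\times R(\overline D)$ is a normal subgroup of $G_e$. Tits' property implies that it is all of $G_e$. Our main theorem says that this subgroup is either trivial or nearly everything, and that the first case singles out a prime.

\begin{theorem}\label{main}
Let $T$ be a thick locally finite tree, and let $G\leq \Aut(T)$ be closed, topologically simple and $2$-transitive on $\partial T$. Exactly one of the following holds.
\begin{enumerate}[(a)]
\item Every $R(D)$ is trivial. In this case there is a prime $p$ such that $G$ has an open pro-$p$ subgroup, and every vertex of $T$ has degree $p^a+1$ for some $a$.
\item Every $R(D)$ is non-trivial. In this case, for every edge $e$ with half-trees $D$ and $\overline D$, the profinite group $G_e/(R(D)\times R(\overline D))$ has an open nilpotent subgroup.
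\end{enumerate}
\end{theorem}

A group whose rigid stabilisers are non-trivial is called \emph{micro-supported}. The conclusion in (a) does not need simplicity (Theorem~\ref{prop}), and it has the following consequence.

\begin{corollary}\label{cordeg}
Unless the degrees of $T$ are $p^a+1$ and $p^b+1$ for one prime $p$, every closed subgroup of $\Aut(T)$ that is $2$-transitive on $\partial T$ is micro-supported. In particular, a thick regular tree carries such a group that is not micro-supported if and only if it is a Bruhat--Tits tree.
\end{corollary}

Earlier general results rest on hypotheses about the local action. Burger and Mozes \cite[\S3.3]{BM} treated simple non-abelian point stabilisers. Radu \cite{Rad} classified the groups whose local actions contain the alternating group, in degree at least $6$. The closest result is due to C.~Reid \cite[Corollary~1.4]{Reid}. Using the classification of finite $2$-transitive groups, he proved that a boundary-$2$-transitive group is micro-supported unless it is locally prosoluble. Part (a) replaces ``prosoluble'' by ``pro-$p$''. Thus it also covers the $(3,4)$-semiregular tree, or the local action $\mathrm{AGL}_1(7)$. Reid found an exceptional class of locally prosoluble groups on the $(21,31)$-semiregular tree, and asked whether it contains a group with trivial rigid stabilisers. By Corollary~\ref{cordeg}, it does not. To our knowledge, part (b) was known only for particular local actions.

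We now turn to limits. The \emph{$k$-closure} $G^{(k)}$ of $G$ consists of the automorphisms of $T$ that agree with some element of $G$ on each ball of radius $k$ \cite{BEW}. We say that $G$ is \emph{FAb} if $U/\overline{[U,U]}$ is finite for every compact open subgroup $U$ of $G$.

\begin{theorem}\label{isolated}
Let $G$ be as in Theorem~\ref{main}. If $G$ is micro-supported and FAb, then $G=G^{(k)}$ for some $k$, and $G$ is an isolated point of $\ST$.
\end{theorem}

\begin{corollary}\label{coracc}
Let $G$ be an accumulation point of $\ST$. Then either $G$ has a compact open subgroup with infinite abelianisation, or $G$ satisfies part $(a)$ of Theorem~\ref{main}.
\end{corollary}

Neither alternative can be dropped. The type-preserving automorphism group of the $6$-regular tree is a micro-supported accumulation point \cite{CR}. For odd $q$, the group $\PSL_2(\mathbf F_q(\!(X)\!))$ is an accumulation point \cite{Stu} and is FAb. So the FAb limits always share the basic features of those found by Stulemeijer, whether or not the converging groups are algebraic.

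We stress what is not proved. We do not know whether every group in case (a) is algebraic, nor whether the converse of Theorem~\ref{isolated} holds.

The proofs go as follows.
\begin{enumerate}
\item Suppose that $G$ acts faithfully on half-trees. Then every chief factor of a vertex stabiliser can be seen far out along any ray. By pushing it along the ray, we show that it is centralised by the fixator of the $1$-neighbourhood of that ray (Proposition~\ref{fitting}).
\item Two such fixators fill out an open subgroup (Lemma~\ref{tidy}). So $G$ is locally pronilpotent, and then locally pro-$p$.
\item Suppose that $G$ is micro-supported. The fixators of two distant half-trees locally generate a commensurated subgroup, and simplicity forces it to be open (Proposition~\ref{distant}).
\item An iterated commutator passes from distant half-trees to complementary ones, at the price of a nilpotent quotient (Theorem~\ref{nilp}).
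\item If $G$ is also FAb, that quotient is finite. A group close to $G$ can then be matched with $G$ one layer at a time (Proposition~\ref{frattini}).
\end{enumerate}

Several ingredients have predecessors. Part (a) is a non-discrete counterpart of the Thompson--Wielandt theorem (see \cite[\S2.1]{BM}). Lemma~\ref{tidy} is the first step of the tidying procedure of G.~Willis \cite{Wil}. The use of commensurated products of locally normal subgroups comes from Caprace, Reid and Willis \cite{CRW}. The commutator argument in Theorem~\ref{nilp} is modelled on the one for subdirect products in \cite{BHMS}. Lemma~\ref{conj} is a variant of \cite[Proposition~3.2]{CR}.

\section{The groups under consideration}

From now on, $T$ is a thick locally finite tree and $G$ is a closed subgroup of $\Aut(T)$ that is $2$-transitive on $\partial T$. We write $B(x,r)$ for the ball of radius $r$ about a vertex $x$. The \emph{root} of a half-tree $D$ is its vertex adjacent to $\overline D$, and $D[i]$ is the set of vertices of $D$ at distance at most $i$ from the root. We write $F(D)=R(\overline D)$ for the pointwise stabiliser of $D$. It is compact, and its normaliser is open.

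By \cite[Lemma~3.1.1]{BM}, the following are equivalent for a closed subgroup of $\Aut(T)$:
\begin{itemize}
\item it is $2$-transitive on $\partial T$;
\item it is non-compact and transitive on $\partial T$;
\item each of its vertex stabilisers is transitive on $\partial T$.
\end{itemize}
Hence the type-preserving subgroup of $G$ is transitive on the geodesic paths of given length that start at a vertex of given type. In particular, $G$ is edge-transitive and $G_x$ is $2$-transitive on the neighbours of $x$. By compactness, every line is the axis of a translation of length $2$ in $G$. If $G$ is topologically simple, then it preserves types, and $G=G_v*_{G_e}G_w$ for every edge $e=\{v,w\}$.

\begin{lemma}\label{basic}
\begin{enumerate}[(i)]
\item For any half-trees $C$ and $D$, some $g\in G$ satisfies $gC\subset D$.
\item Open subgroups of $G$ have open orbits on $\partial T$. For $\eta\in\partial T$, open subgroups of $G_\eta$ have open orbits on $\partial T\setminus\{\eta\}$.
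\item Let $K\leq G$ fix a vertex $o$. Suppose that a single $K$-orbit contains all ends of a half-tree $D$ with $o\notin D$. Then, for every $x\in D$, the group $K_x$ is transitive on the neighbours of $x$ that are further from $o$ than $x$.
\item If $f\in G\setminus\{1\}$ fixes a vertex, then there is a conjugate $f'$ of $f$ whose fixed tree is disjoint from that of $f$. The product $ff'$ is hyperbolic.
\item If $G$ is topologically simple, then an open subgroup containing a hyperbolic element is equal to $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The half-tree $D$ contains half-trees with roots of both types.

(ii) This is the open mapping theorem for transitive actions of $\sigma$-compact groups.

(iii) Take ends beyond two such neighbours. An element of $K$ mapping one end to the other also maps the corresponding rays from $o$ to each other.

(iv) The fixed tree of $f$ is a proper subtree, so it lies in a half-tree $D$. Conjugate by an element mapping $D$ into $\overline D$. Two elliptic elements with disjoint fixed trees have a hyperbolic product \cite[I.6.5]{Serre}.

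(v) Let $O$ be such a subgroup. Its orbits on $\partial T$ are open, hence closed and infinite, so each of them contains the attracting end of the hyperbolic element. Thus $O$ is non-compact and transitive on $\partial T$, hence edge-transitive. So $G=OG_e$, and $O$ has finite index. By simplicity, $O=G$.
\end{proof}

By (i), if one rigid stabiliser is non-trivial, then all of them are.

\section{Groups acting faithfully on half-trees}

\subsection{Fixators of thickened rays}

For a profinite group $U$, let $\Fit(U)$ be the set of elements whose image in every finite continuous quotient lies in the Fitting subgroup. This is a closed normal pronilpotent subgroup. Recall that the Fitting subgroup of a finite group is the intersection of the centralisers of its chief factors \cite[5.2.9]{Rob}. By a \emph{chief factor} of $U$ we mean a quotient $X/Y$, where $Y<X$ are open normal subgroups of $U$ with no normal subgroup strictly between them.

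\begin{proposition}\label{fitting}
Assume that $G$ is not micro-supported, and let $(x_0,x_1,\dots)$ be a ray. Let $A$ be the group of elements of $G$ that fix every neighbour of every $x_n$. Then $A\leq\Fit(G_{x_0})$.
\end{proposition}
\begin{proof}
Put $A_0=G_{x_0}$, and let $A_{n+1}$ be the subgroup of $A_n$ fixing all neighbours of $x_n$. Since $A_n$ fixes $x_n$, the group $A_{n+1}$ is open and normal in $A_n$. Moreover $A=\bigcap_n A_n$.

Suppose that $A$ fails to centralise some chief factor of $A_0$. Let $K$ be the centraliser of that factor, which is an open normal subgroup of $A_0$. Call a chief factor of $A_n$ \emph{bad} if it is centralised by $K\cap A_n$ but not by $A$. Thus $A_0$ has a bad chief factor.

\begin{claim}\label{c1}
If $X/Y$ is a bad chief factor of $A_n$, then $A_{n+1}$ has a bad chief factor $X'/Y'$ with $Y'=Y\cap A_{n+1}$.
\end{claim}
\begin{claimproof}
As $A\leq A_{n+1}$, the group $[X,A_{n+1}]\leq X\cap A_{n+1}$ is not contained in $Y$. Hence $X/Y$ is isomorphic to $M=(X\cap A_{n+1})/Y'$, compatibly with the action of $A_n$. The minimal normal subgroups of $A_{n+1}/Y'$ contained in $M$ generate a non-trivial $A_n$-invariant subgroup of $M$, so they generate $M$. One of them is therefore not centralised by $A$. It is centralised by $K\cap A_{n+1}$.
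\end{claimproof}

For $n\geq1$, let $D_n$ be the half-tree with root $x_n$ that does not contain $x_{n-1}$. By Lemma~\ref{basic}(ii), there is $m\geq 1$ such that a single $K$-orbit contains all ends of $D_m$. By Claim~\ref{c1}, the group $A_m$ has a bad chief factor $X/Y$. Now $A_m$ acts faithfully on $D_m$, and $Y$ is open. So there is $r\geq m$ such that $Y$ contains the fixator in $A_m$ of $D_m\cap B(x_0,r)$. For $m\leq n\leq r$, let $N_n$ be the fixator in $A_n$ of $D_n\cap B(x_0,r)$. It is an open normal subgroup of $A_n$.

\begin{claim}\label{c2}
For $m\leq n\leq r$, the group $A_n$ has a bad chief factor $X/Y$ with $Y\geq N_n$.
\end{claim}
\begin{claimproof}
This holds for $n=m$. Assume it for some $n<r$. Claim~\ref{c1} gives a bad chief factor $X'/Y'$ of $A_{n+1}$ with $Y'\geq N_n\cap A_{n+1}$. Let $Z$ be its centraliser in $A_{n+1}$.

The group $K_{x_n}$ fixes $x_0,\dots,x_n$, so it normalises $A_{n+1}$. By Lemma~\ref{basic}(iii), it is transitive on the neighbours of $x_n$ other than $x_{n-1}$. Therefore
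\[
N_n\cap A_{n+1}=\bigcap_{c\in K_{x_n}}cN_{n+1}c^{-1},
\]
where the right hand side involves finitely many normal subgroups of $A_{n+1}$. By the Jordan--H\"older theorem for groups with operators, $X'/Y'$ is $A_{n+1}$-isomorphic to a chief factor of $A_{n+1}/cN_{n+1}c^{-1}$, for some $c\in K_{x_n}$. Conjugating by $c^{-1}$, we obtain a chief factor of $A_{n+1}/N_{n+1}$ with centraliser $c^{-1}Zc$. But
\[
[c,A_{n+1}]\subset K\cap A_{n+1}\subset Z,
\]
so $c^{-1}Zc=Z$. Hence this chief factor is bad.
\end{claimproof}

Since $D_r\cap B(x_0,r)=\{x_r\}$, we have $N_r=A_r$. This contradicts Claim~\ref{c2} for $n=r$.
\end{proof}

\subsection{The residue characteristic}

Fix a line $(x_n)_{n\in\mathbf Z}$. For an interval $I\subset\mathbf Z$, let $S_I$ be the group of elements of $G$ that fix every neighbour of $x_i$ for all $i\in I$.

\begin{lemma}\label{tidy}
For $n$ large enough, $S_{[-n,n]}=S_{(-\infty,n]}\,S_{[-n,\infty)}$.
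\end{lemma}
\begin{proof}
Consider the permutation group induced by $S_{[j-s,j]}$ on the neighbours of $x_{j+1}$. It decreases with $s$. By compactness, for $s$ at least some $s_0$, it equals the group induced by $S_{(-\infty,j]}$. The line is the axis of a translation of length $2$, so $s_0$ can be chosen independently of $j$.

Let $2n\geq s_0$. For every $j\geq n$ we then have $S_{[-n,j]}=S_{(-\infty,j]}S_{[-n,j+1]}$. By induction, $S_{[-n,n]}=S_{(-\infty,n]}S_{[-n,j]}$ for all $j\geq n$. Let $j$ tend to infinity and use compactness.
\end{proof}

\begin{theorem}\label{prop}
Assume that $G$ is not micro-supported. Then there is a prime $p$ such that $G$ has an open pro-$p$ subgroup, and $\deg(x)-1$ is a power of $p$ for every vertex $x$.
\end{theorem}
\begin{proof}
Let $V=\Fit(G_{x_0})$. By Proposition~\ref{fitting}, $V$ contains both factors in Lemma~\ref{tidy}. So $V$ is open. It is the direct product of its Sylow subgroups $V_p$, and only primes not exceeding the degrees of $T$ occur. Since $G_{x_0}$ is infinite, some $V_p$ is infinite.

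For $g\in G$, the Sylow $p$-subgroup of the open subgroup $V\cap gVg^{-1}$ has finite index in both $V_p$ and $gV_pg^{-1}$. Hence the elements of $G$ that centralise an open subgroup of $V_p$ form a normal subgroup $Z$ of $G$.

Suppose that $V_\ell\neq1$ for some prime $\ell\neq p$. As $V_\ell\leq Z$, Lemma~\ref{basic}(iv) gives a hyperbolic element $a\in Z$. It centralises an open subgroup $V'$ of $V_p$, which we may take to be normal in $G_{x_0}$. Then $V'$ fixes the attracting end of $a$. Since $G_{x_0}$ is transitive on $\partial T$, the group $V'$ fixes every end, so it is trivial. This is impossible because $V_p$ is infinite. Thus $V=V_p$.

Finally, by Lemma~\ref{basic}(ii) and (iii), there is a half-tree $D$ such that for every $x\in D$, the pro-$p$ group $V_x$ is transitive on a set of size $\deg(x)-1$. Both types of vertices occur in $D$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cordeg}]
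The first assertion is contained in Theorem~\ref{prop}. For a prime power $q$, the $(q+1)$-regular tree is the Bruhat--Tits tree of $\PSL_2(\mathbf F_q(\!(X)\!))$, whose non-trivial elements fix at most two ends. Conversely, no simple algebraic group of rank $1$ is micro-supported, because the ends of a half-tree are Zariski dense in its flag variety.
\end{proof}

\section{Micro-supported groups}

In this section, $G$ is topologically simple and micro-supported. Two subgroups are \emph{commensurate} if their intersection has finite index in both.

\subsection{Independence of distant half-trees}

\begin{lemma}\label{mover}
For every vertex $x$, there is a half-tree $C$ such that $F(C)\cap G_x$ acts non-trivially on the neighbours of $x$.
\end{lemma}
\begin{proof}
Take any half-tree $C$, a non-trivial $f\in F(C)$, and an end $\eta$ with $f\eta\neq\eta$. Let $O$ be the stabiliser of $C$ in $G_\eta$. For $u\in O$ we have $uf\eta=ufu^{-1}\eta\in F(C)\eta$. By Lemma~\ref{basic}(ii), the orbit $F(C)\eta$ has non-empty interior. By Lemma~\ref{basic}(iii), the conclusion holds for all vertices $x$ of some half-tree. These include vertices of both types, and we conclude by conjugation.
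\end{proof}

\begin{lemma}\label{amalgam}
Let $e=\{v,w\}$ be an edge. For $x\in e$, let $L_x$ be a closed normal subgroup of $G_x$ that acts non-trivially on the neighbours of $x$. Then $G_e=(L_v\cap G_e)(L_w\cap G_e)$.
\end{lemma}
\begin{proof}
Let $N$ be the right hand side, a closed normal subgroup of $G_e$. Since $G_x$ is $2$-transitive on the neighbours of $x$, the group $L_x$ is transitive on them, so $G_x=L_xG_e$. We thus have homomorphisms
\[
G_x\to G_x/L_x\cong G_e/(L_x\cap G_e)\to G_e/N\qquad(x\in e),
\]
which agree on $G_e$. They define a continuous surjection from $G=G_v*_{G_e}G_w$ onto $G_e/N$. Its kernel contains $L_v\neq1$, so it is all of $G$.
\end{proof}

\begin{proposition}\label{distant}
There are disjoint half-trees $C$ and $C'$ such that, for every compact open subgroup $U$ stabilising both, the group $(F(C)\cap U)(F(C')\cap U)$ is open.
\end{proposition}
\begin{proof}
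Take a half-tree $C$ and a non-trivial $f\in F(C)$. Let $f'=gfg^{-1}$ be as in Lemma~\ref{basic}(iv), and put $C'=gC$. Let $U$ be as in the statement, and set
\[
L=(F(C)\cap U)(F(C')\cap U).
\]
This is a compact normal subgroup of $U$.

We first show that all conjugates of $L$ are commensurate. Let $h\in F(C)$ and $u\in U\cap h^{-1}Uh$. Since $u$ normalises $F(C)$, we have $huh^{-1}u^{-1}\in F(C)\cap U\leq L$. Hence $h(L\cap h^{-1}Uh)h^{-1}\leq L$. The same holds for $h^{-1}$, so $h$ commensurates $L$. Likewise $F(C')$ commensurates $L$. The commensurator of $L$ therefore contains $U$ and the hyperbolic element $ff'$. By Lemma~\ref{basic}(v), it is $G$.

By Lemma~\ref{basic}(i), every $F(D)$ lies in a conjugate of $F(C)$. It follows that $F(D)\cap L$ has finite index in $F(D)$ for every half-tree $D$.

Now let $e=\{v,w\}$ be an edge and let $x\in e$. The group $L\cap G_x$ has open normaliser, so it has finitely many $G_x$-conjugates. Their intersection $L_x^0$ is a closed normal subgroup of $G_x$ that is commensurate with $L$. By Lemma~\ref{mover}, choose $D$ such that $E=F(D)\cap G_x$ acts non-trivially on the neighbours of $x$. The image of $E$ in $G_x/L^0_x$ is finite and has finitely many conjugates. By Dicman's lemma \cite[14.5.7]{Rob}, a finite conjugation-invariant set of elements of finite order generates a finite group. So the group $L_x$ generated by $L_x^0$ and the $G_x$-conjugates of $E$ contains $L_x^0$ with finite index.

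Thus $L_v$ and $L_w$ are commensurate with $L$, and they satisfy the hypotheses of Lemma~\ref{amalgam}. Hence $G_e$ is the product of two normal subgroups commensurate with $L$. So $G_e$ is itself commensurate with $L$, and $L$ is open.
\end{proof}

\subsection{Independence of complementary half-trees}

\begin{theorem}\label{nilp}
For every edge $e$ with half-trees $D$ and $\overline D$, the group $G_e/(R(D)\times R(\overline D))$ has an open nilpotent subgroup.
\end{theorem}
\begin{proof}
Let $C$ and $C'$ be as in Proposition~\ref{distant}, and let $t$ be the distance between their roots. Let $D_1,\dots,D_m$ be the half-trees contained in $D$ whose roots are at distance $t$ from the root of $D$. Define $D'_1,\dots,D'_n\subset\overline D$ in the same way. Let $U$ be the fixator of $D[t]\cup\overline D[t]$, and put
\[
F_i=F(D_i)\cap U,\qquad F'_j=F(D'_j)\cap U.
\]
These are normal subgroups of $U$, and they satisfy $\bigcap_iF_i\leq R(\overline D)$ and $\bigcap_jF'_j\leq R(D)$.

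The path between the roots of $D_i$ and $D'_j$ has length $2t+1$. It therefore contains a $G$-translate of the path from the root of $C$ to the root of $C'$. So some $g\in G$ satisfies $D_i\subset gC$ and $D'_j\subset gC'$. By Proposition~\ref{distant}, each $F_iF'_j$ is open. Hence so is $V=\bigcap_{i,j}F_iF'_j$.

The term $\gamma_{mn}(V)$ of the lower central series lies in the iterated commutator of the $mn$ groups $F_iF'_j$, taken in any fixed order. Commutators of normal subgroups distribute over products. So this iterated commutator is a product of iterated commutators, each obtained by choosing either $F_i$ or $F'_j$ for every pair $(i,j)$. Each of these lies in the intersection of its entries.

In any such choice, either every $F_i$ occurs or every $F'_j$ occurs. Indeed, if some $F_i$ is never chosen, then $F'_j$ is chosen for the pair $(i,j)$, for every $j$. Therefore $\gamma_{mn}(V)\leq R(D)\times R(\overline D)$.
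\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{basic}(i), the rigid stabilisers are all trivial or all non-trivial. Apply Theorem~\ref{prop} in the first case and Theorem~\ref{nilp} in the second.
\end{proof}

\section{Convergence in the Chabauty space}

In this section, $G$ is topologically simple, micro-supported and FAb.

\subsection{Finite-range independence}

A nilpotent profinite group with finite abelianisation is finite. So Theorem~\ref{nilp} shows that $R(D)\times R(\overline D)$ is open for every half-tree $D$. For an edge $e=\{v,w\}$, put $B(e,k)=B(v,k)\cap B(w,k)$. By edge-transitivity, there is $k\geq1$ with the following property, for every edge $e$ and each of its half-trees $D$:
\begin{equation}\label{I}
\text{if $g\in G$ fixes $B(e,k)$ pointwise, then $g$ agrees on $D$ with an element of $R(D)$.}
\end{equation}
The next lemma is a case of \cite[Theorem~5.4]{BEW}. We include the short proof.

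\begin{lemma}\label{kclosed}
We have $G=G^{(k)}$.
\end{lemma}
\begin{proof}
Let $\gamma\in G^{(k)}$ fix the $k$-neighbourhood of a non-empty finite subtree $Y$. Let $z\notin Y$ be joined to $Y$ by an edge $e$, and let $D$ be the half-tree of $e$ containing $z$. Choose $g\in G$ agreeing with $\gamma$ on $B(z,k)$. Then $g$ fixes $B(e,k)$, so it agrees on $D$ with some $f\in R(D)$. The element $f^{-1}\gamma$ fixes the $k$-neighbourhood of $Y\cup\{z\}$. By induction, every element of $G^{(k)}$ is a limit of elements of $G$.
\end{proof}

\begin{lemma}\label{supplement}
There is $i\geq k$ with the following property, for every half-tree $D$. If an open normal subgroup of $R(D)$ induces the same permutation group on $D[i]$ as $R(D)$, then it equals $R(D)$.
\end{lemma}
\begin{proof}
There are two orbits of half-trees, so we may fix $D$. Write $R=R(D)$. It suffices to find an open subgroup of $R$ that is killed by every continuous surjection $\pi$ from $R$ onto a finite simple group $S$.

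The group $R$ is a quotient of the compact open subgroup $R\times R(\overline D)$. So $\overline{[R,R]}$ is open in $R$, and this deals with abelian $S$.

Choose $t$ such that $R$ moves a vertex of $D$ at distance $t$ from the root. Let $D_1,\dots,D_m\subset D$ be the half-trees rooted at that distance. The stabiliser of $D$ normalises $R$ and permutes the $D_j$ transitively, so $R$ stabilises none of them. The group $P=\prod_jR(D_j)$ is normal in $R$, and it is open in $R$ by \eqref{I}.

Suppose that $\pi(P)\neq1$. Then $\pi(P)=S$, and each $\pi(R(D_j))$ is normal in $S$. So $\pi(R(D_j))=S$ for some $j$. After conjugating by an element of $R$, the same holds for some $j'\neq j$. These two groups commute, so $S$ is abelian. Hence $\overline{[R,R]}\cap P$ has the required property.
\end{proof}

\subsection{Groups that agree with $G$ on a large ball}

Fix $i$ as in Lemma~\ref{supplement}, and put $r=i+1$.

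\begin{proposition}\label{frattini}
Let $\Gamma\leq G$ be a closed edge-transitive subgroup. Suppose that $\Gamma_x$ and $G_x$ induce the same permutation group on $B(x,r)$, for every vertex $x$. Then $\Gamma=G$.
\end{proposition}
\begin{proof}\setcounter{claim}{0}
Call a finite set of vertices \emph{good} if every element of $G$ agrees on it with an element of $\Gamma$. Balls of radius $r$ are good, and so are subsets of good sets. Call a finite subtree \emph{full} if each of its vertices is a leaf or has all its neighbours in the subtree.

\begin{claim}\label{c3}
Let $D$ be a half-tree of an edge $e$. Let $Y$ be a good full subtree with $B(e,k)\subset Y$ and $Y\cap D=D[i]$. Then $Z=Y\cup D[i+1]$ is good.
\end{claim}
\begin{claimproof}
We argue by induction on $|Y|$. If $Y\setminus D\subset B(e,k)$, then $Z$ lies in the ball of radius $r$ about the root of $D$, and we are done.

Otherwise, take a vertex of $Y\setminus D$ as far from $e$ as possible, and let $y$ be its neighbour towards $e$. Let $\Omega$ be the set of neighbours of $y$ that are further from $D$ than $y$. They are all leaves of $Y$. The induction hypothesis applies to $Y\setminus\Omega$, so $Z\setminus\Omega$ is good.

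Let $\Gamma_1$ be the group of elements of $\Gamma$ that agree on $Z\setminus\Omega$ with an element of $R(D)$. It stabilises $\Omega$. Let $\Gamma_2$ be the kernel of its action on $\Omega$. Let $\overline R$ be the permutation group induced by $R(D)$ on $D[i+1]$. Since $Z\setminus\Omega$ is good, $\Gamma_1$ maps onto $\overline R$. So the image $N$ of $\Gamma_2$ is normal in $\overline R$.

Let $f\in R(D)$. Since $Y$ is good, some $\gamma\in\Gamma$ agrees with $f$ on $Y$. By \eqref{I} applied to $f^{-1}\gamma$, the element $\gamma$ agrees on $D$ with an element of $R(D)$. It also fixes $Y\setminus D$, so $\gamma\in\Gamma_2$. Thus $N$ and $\overline R$ induce the same group on $D[i]$, and Lemma~\ref{supplement} gives $N=\overline R$. In other words, every element of $R(D)$ agrees on $Z$ with an element of $\Gamma$.

Finally, let $g\in G$, and choose $\gamma\in\Gamma$ agreeing with $g$ on $Y$. By \eqref{I}, the element $\gamma^{-1}g$ agrees on $Z$ with an element of $R(D)$, hence with an element of $\Gamma$.
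\end{claimproof}

Suppose that $B(x,n)$ is good, where $n\geq r$. Apply Claim~\ref{c3} in turn to each half-tree that does not contain $x$ and whose root is at distance $n-i$ from $x$. We find that $B(x,n+1)$ is good. So all balls are good, and $\Gamma$ is dense in $G$.
\end{proof}

\begin{lemma}\label{conj}
Let $e=\{v,w\}$ be an edge, and let $H\leq\Aut(T)$ be closed, type-preserving and edge-transitive. Suppose that $H_x$ and $G_x$ induce the same permutation group on $B(x,r)$ for both $x\in e$. Then $H$ is conjugate to $G$ in $\Aut(T)$.
\end{lemma}
\begin{proof}
A \emph{chart} at a vertex $x$ is the restriction to $B(x,r)$ of a product $gh$, where $g\in G$, $h\in H$ and $hx\in e$. By hypothesis, a given chart at $x$ can be written in this form with any prescribed such $h$. If $y$ is adjacent to $x$, choose $h$ mapping $\{x,y\}$ to $e$. This shows that every chart at $x$ is compatible with some chart at $y$.

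Start with the identity at $v$ and work outwards. In a tree, the new ball $B(y,r)$ meets the balls already treated only inside $B(x,r)$. We therefore obtain a map $\sigma\colon T\to T$ that restricts to a chart at every vertex. It is a type-preserving covering map, hence an automorphism.

Let $h_1\in H$. If $\sigma=gh$ on $B(x,r)$, then $\sigma=g'hh_1^{-1}$ on $B(h_1x,r)$ for some $g'\in G$. So $\sigma h_1\sigma^{-1}$ agrees with $g'g^{-1}$ on $B(\sigma x,r)$. Hence $\Gamma=\sigma H\sigma^{-1}$ lies in $G^{(r)}$, which equals $G$ by Lemma~\ref{kclosed}. For every vertex $x$, the groups induced by $\Gamma_x$ and $G_x$ on $B(x,r)$ have the same order, so they coincide. Proposition~\ref{frattini} now gives $\Gamma=G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{isolated}]
The first assertion is Lemma~\ref{kclosed}.

Meeting a given compact open subset of $\Aut(T)$ is a clopen condition in the Chabauty topology \cite[\S2]{CR}. So the closed subgroups $H$ for which $H_x$ and $G_x$ induce the same group on $B(x,r)$, for $x=v,w$, form a neighbourhood of $G$. If such an $H$ is topologically simple and $2$-transitive on $\partial T$, then it is type-preserving and edge-transitive. By Lemma~\ref{conj}, it is conjugate to $G$.

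The conjugacy class of $G$ is therefore open among the topologically simple boundary-$2$-transitive closed subgroups. Two such subgroups are isomorphic if and only if they are conjugate \cite[Proposition~A.1]{Rad}. So the class of $G$ is an open point of $\ST$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coracc}]
By Theorem~\ref{isolated}, an accumulation point that is FAb is not micro-supported. It therefore satisfies part (a) of Theorem~\ref{main}.
\end{proof}

\end{document}
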